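# Global well-posedness of KdV for rough and non-decaying perturbations of the pole-free solution of $P_I^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Dubrovin and Minakov solved the KdV equation for compactly supported perturbations of the pole-free solution $U\sim\sqrt[3]{-6x}$ of $P_I^2$. We prove global well-posedness in $U+H^s$ for every $s\ge-1$, and show that it fails for $s<-1$. We also prove it in a larger space containing non-decaying and growing perturbations, among them all bounded Hölder functions. The results hold for every smooth background solution with bounded spatial derivatives, including zero.

## 1. Introduction

We write KdV as
$$u_t=-u'''+6uu'. \tag{1}$$
Solutions are real, primes denote $\partial_x$, and $\langle x\rangle=(1+x^2)^{1/2}$. Let $U$ be the real pole-free joint solution [5] of
$$U_t+UU_x+\tfrac1{12}U_{xxx}=0,\qquad U_{xxxx}+10U_x^2+20UU_{xx}+40(U^3-6tU+6x)=0. \tag{2}$$
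The substitution $u(x,t)=-2U(x,12t)$ turns the first equation into (1).

### Previous results

Dubrovin and Minakov [6, Theorem 1.4] use a Riemann–Hilbert problem to construct a global smooth solution for data in $U(\cdot,t_0)+C_c^\infty$. They also treat compactly supported perturbations of bounded variation. The strongest related results I know are the following.

* **Unbounded data.** Menikoff [17] and Bondareva–Shubin [2] treat smooth sublinear data with decaying derivatives. Kenig–Ponce–Vega [11] treat Schwartz perturbations of certain polynomials. Kong–Kotani–Zhang [15] allow oscillating data bounded below by $-C\langle x\rangle^\alpha$, $\alpha<1$. They need many derivatives and an upper bound, which excludes $U$.
* **General bounded data.** Zhang [19], using Kotani's construction, obtains global classical solutions for data in $W^{5,\infty}$.
* **Rough data.** KdV is well-posed in $H^{-1}(\mathbb T)$ [9] and $H^{-1}(\mathbb R)$ [13], but not in $H^s(\mathbb R)$ for $s<-1$ [18]. Laurens [16] treats $H^{-1}$ perturbations of certain bounded backgrounds. White noise data are treated in [12].
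* **Uniqueness.** Bounded solutions are unique [4]. See [20] for rough "Green solutions" with a semibounded Lax operator.

### New results

A *background* is a $C^\infty$ solution $V$ of (1) on $\mathbb R^2$ such that $\partial_x^kV$ is bounded on $\mathbb R\times[-T,T]$ for all $k\ge1$ and $T>0$. Thus $|V|\le C_T\langle x\rangle$. For $u=V+q$, equation (1) reads
$$q_t=-q'''+6qq'+6(Vq)'. \tag{3}$$
Define
$$X=\{a'+\langle x\rangle b:\ a,\ b',\ \langle x\rangle^{2/5}b\in L^2(\mathbb R)\},$$
normed by the infimum over representations. By Lemmas 5 and 6, $X$ contains:

* $H^{-1}(\mathbb R)$, and $L^p(\mathbb R)$ for $1\le p<\infty$;
* all periodic $L^2_{\rm loc}$ functions, of any period;
* $\langle x\rangle^\alpha H^s_{\rm ul}$ for $0\le\alpha<\frac1{10}$ and $s>2\alpha$, where $H^s_{\rm ul}$ is the uniformly local Sobolev space.

**Theorem 1.** *Let $V$ be a background, and let $E=X$ or $E=H^s(\mathbb R)$ with $s\ge-1$. For every $T$, the solution map of (3) extends uniquely from Schwartz data to a continuous map $E\to C([-T,T];E)$.*

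*The function $u=V+q$ lies in $L^2_{\rm loc}(\mathbb R^2)$, depends continuously on the data in that space, and solves (1) in distributions. The same holds for any initial time. The evolution maps are homeomorphisms of $E$ and satisfy $\Phi_{t_2,t_1}\Phi_{t_1,t_0}=\Phi_{t_2,t_0}$. If $q(0)\in\bigcap_kH^k$, then $u\in C^\infty(\mathbb R^2)$.*

Call a solution of (1) on $\mathbb R\times[0,T]$ *tame* if it is $C^\infty$ and $|u|\le C\langle x\rangle$. No bound on its derivatives is assumed.

**Theorem 2.** *A tame solution is determined by its initial value. If that value lies in $V(0)+X$, the solution is the one given by Theorem 1.*

**Theorem 3.** *For every background and every $T>0$ there are data $q_j(0)\in C_c^\infty$, tending to $0$ in $H^s$ for all $s<-1$, such that $q_j(t)\not\to0$ in distributions for almost every $t\in[0,T]$.*

**Corollary 4.** *The function $-2U(x,12t)$ is a background. Hence the KdV equation in (2) is globally well-posed in $U+H^s$ exactly when $s\ge-1$. It also defines a continuous group on the affine space $\sqrt[3]{-6x}+X$.*

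This removes the compact support assumption of [6], and the need for any decay, and it reaches the sharp Sobolev exponent. To my knowledge Theorem 1 is new even for $V=0$. There it lowers the regularity needed for general non-decaying data from $W^{5,\infty}$ to $H^s_{\rm ul}$ with any $s>0$.

For rough data, uniqueness is meant as in [13]: all approximations by Schwartz perturbations have the same limit. I do not extend the Riemann–Hilbert representation of [6], and I do not claim that $\frac1{10}$ is optimal. The classes treated in [9, 11, 12, 15] are not subsumed.

### Method

The operator $-\partial^2+u$ need not be bounded below, so the negative-energy Green's function used in [13, 16] is unavailable. We use two substitutes.

The first is a change of unknown whose spectral parameter depends on $x$ (Section 4). For a constant parameter, the new unknown is essentially the logarithm of the diagonal Green's function used in [4, 13, 14]. The smoothing argument follows Kato [10]; see also [3].

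The second is a rigidity statement that needs uniform bounds only locally in $x$ (Section 5). It adapts Bennewitz's proof of the Borg–Marchenko theorem [1] to the time-dependent Lax system.

## 2. Function spaces

We use two families of weights, indexed by $K=0,1,2,\dots$:

* **(X)** $\Lambda=\langle x\rangle+K$ and $\omega=\Lambda^{4/5}$;
* **(H)** $\Lambda=1+K\langle x/K\rangle^{-1}$ (with $\Lambda=1$ for $K=0$) and $\omega=\Lambda$.

In both cases, uniformly in $K$, for each $k\ge1$,
$$1\le\omega\le\Lambda\le\omega^{5/4},\quad |\Lambda^{(k)}|+|\omega^{(k)}|\lesssim1,\quad \langle x\rangle(|\Lambda'|+|\Lambda''|)\lesssim\Lambda,\quad \frac{|\omega'|}{\omega}\le\frac{|\Lambda'|}{\Lambda}. \tag{4}$$
Define $Y=Y_K$ and $Z=Z_K$ by
$$\|f\|_Y^2=\int f'^2+\omega f^2,\qquad \|q\|_Z=\inf\{\|a\|_2+\|b\|_Y:\ q=a'+\Lambda b\}.$$
Then $Z_0=X$ in case (X) and $Z_0=H^{-1}$ in case (H). Both embed continuously in $H^{-1}_{\rm loc}$.

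Integrating $(\omega^{1/2}f^2)'$ gives $\|\omega^{1/4}f\|_\infty\lesssim\|f\|_Y$. Hence, uniformly in $K$,
$$\|fg\|_Y\lesssim\|f\|_Y\|g\|_Y,\qquad \int\Lambda|f_1f_2f_3|\lesssim\|f_1\|_Y\|f_2\|_Y\|f_3\|_Y. \tag{5}$$

**Lemma 5.**

*(a) The operator $A=-\partial^2+4\Lambda$ is an isomorphism $Y\to Z$, and $H^{-1}$, $L^1$ and $\Lambda^{1/2}L^2$ embed in $Z$. All bounds are uniform in $K$. Moreover $C_c^\infty$ is dense in $Z$.*

*(b) A set $Q\subset Z_0$ is precompact if and only if $\sup_{q\in Q}\|q\|_{Z_K}\to0$ as $K\to\infty$.*

*Proof.* (a) Since $Af=(-f')'+4\Lambda f$, the map $A:Y\to Z$ is bounded. It is injective because $Af=0$ makes $f^2$ convex.

Let $Y^\sharp\subset Y$ have squared norm $\int f'^2+\Lambda f^2$. By Lax–Milgram, $A$ maps $Y^\sharp$ isomorphically onto its dual, with uniform bounds. The dual contains $H^{-1}$, $L^1$ and $\Lambda^{1/2}L^2$, which gives the embeddings. Surjectivity and the bound on $A^{-1}$ follow from
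$$a'+\Lambda b=A(b/4)+(a+b'/4)',$$
whose last term is in $H^{-1}$. Density follows from the density of $C_c^\infty$ in $Y$.

(b) Replacing $b$ by $(\Lambda_0/\Lambda_K)b$ shows that $\|q\|_{Z_K}\lesssim\|q\|_{Z_0}$. For $q\in C_c^\infty$ we have $\|q\|_{Z_K}\le\|q/\Lambda_K\|_{Y_K}\to0$. These two facts give uniform convergence on precompact sets.

Conversely, suppose $\sup_Q\|q\|_{Z_K}<\varepsilon$. Write
$$q=(a'+\Lambda_0b)+(\Lambda_K-\Lambda_0)b,\qquad \|a\|_2+\|b\|_{Y_K}<\varepsilon.$$
The first term has $Z_0$ norm less than $\varepsilon$. Multiplication by $\Lambda_K-\Lambda_0$ is compact from $Y_0$ to $L^2\subset Z_0$, because $(\Lambda_K-\Lambda_0)^2/\omega_0\to0$ at infinity. So $Q$ is totally bounded. ∎

**Lemma 6.** *The space $X$ contains the classes listed in Section 1.*

*Proof.* We have $L^p\subset H^{-1}$ for $1\le p\le2$, and $L^p\subset\langle x\rangle^{1/2}L^2$ for $2<p<\infty$.

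For the other classes, write $q=\sum_{m\in\mathbb Z}q_m$ with a partition of unity by translates of a bump function. Let $f_m$ be the convolution of $q_m$ with an even, compactly supported mollifier of width $\langle m\rangle^{-1/2}$. Then $q_m-f_m=a_m'$, with $a_m$ supported near $\operatorname{supp}q_m$. Take $a=\sum a_m$ and $b=\langle x\rangle^{-1}\sum f_m$. Plancherel's theorem gives
$$\|q\|_X^2\lesssim\sum_m\int\Big[\min(\xi^{-2},\xi^2\langle m\rangle^{-2})+\langle m\rangle^{-6/5}\Big]|\hat q_m(\xi)|^2d\xi.$$
For $0<s\le1$ the minimum is at most $|\xi|^{2s}\langle m\rangle^{-1-s}$. This handles $\langle x\rangle^\alpha H^s_{\rm ul}$. For periodic $q$, use translates by the period. Then $|\hat q_m|$ does not depend on $m$, and the sum of the brackets is bounded in $\xi$. ∎

## 3. Schwartz solutions

Let $P$ be a polynomial in $f,f',\dots$ without constant term. The derivative of $\int P$ in the direction $Vf'$ is
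$$\int -V'P+\sum_k\frac{\partial P}{\partial f^{(k)}}\sum_{i=1}^k\binom ki V^{(i)}f^{(k+1-i)}. \tag{6}$$
The integrand consists of monomials of $P$, possibly with fewer derivatives, with bounded coefficients. The undifferentiated $V$ does not occur.

**Lemma 7.** *For $q(0)\in\mathcal S$, equation (3) has a unique solution in $C^1(\mathbb R;\mathcal S)$. For each integer $k\ge0$, $\sup_{|t|\le T}\|q(t)\|_{H^k}$ is bounded in terms of $V$, $T$, $k$ and $\|q(0)\|_{H^k}$.*

*Proof.* In (3), replace $V$ by $V\chi(x/L)$, where $\chi$ is a cutoff. The spatial derivatives of this coefficient are bounded uniformly in $L\ge1$. The usual parabolic regularization gives local solutions in every $H^k$. The following bounds are uniform in $L$.

The KdV part of (3) conserves
$$\int q^2,\qquad\int q'^2+2q^3,\qquad\int q''^2+10qq'^2+5q^4. \tag{7}$$
The remaining part is $6Vq'+6V'q$. By (6), the Gagliardo–Nirenberg inequality and Gronwall's lemma, we obtain successively the bounds for $k=0,1,2$. For $k\ge3$, the standard commutator estimate gives
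$$\Big|\frac d{dt}\|q\|_{H^k}^2\Big|\lesssim(1+\|q'\|_\infty)\|q\|_{H^k}^2.$$
So the solutions are global.

Put $N_{m,k}=\sum_{i\le k}\int\langle x\rangle^m(q^{(i)})^2$. Since $|V|\lesssim\langle x\rangle$, integration by parts, first with truncated weights, gives $|\frac d{dt}N_{m,k}|\lesssim N_{m,k}+N_{m-1,k+1}$. Induction on $m$ bounds all Schwartz seminorms. We let $L\to\infty$ by compactness. The $L^2$ estimate for the difference of two solutions gives uniqueness. ∎

## 4. The a priori estimate

Space-time norms are taken over $\mathbb R\times[-T,T]$.

**Proposition 8.** *Fix $V$ and $T$. There are $\delta,C>0$, independent of $K$, with the following property. If $q$ is a Schwartz solution of (3) and $\varepsilon:=\|q(0)\|_Z\le\delta$, then*
$$\sup_{|t|\le T}\|q(t)\|_Z\le C\varepsilon. \tag{8}$$
*Moreover, there is a function $g$ with $\sup_{|t|\le T}\|g/\Lambda\|_Y\le C\varepsilon$ such that, for all $\zeta\in C_c^\infty(\mathbb R)$,*
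$$\|\zeta(q-g)\|_{L^2_{t,x}}\le C_\zeta\,\varepsilon\,\big(1+\|\zeta g\|_{L^2_{t,x}}\big), \tag{9}$$
*with $C_\zeta$ independent of $K$.*

*Proof.* All constants below are independent of $K$.

**Step 1: change of unknown.** Put $n=e^{-4\theta}-1$, $v=\theta'$, and
$$M(\theta)=v'+v^2+\Lambda n=-A\theta+\big[v^2+\Lambda(n+4\theta)\big].$$
By (5) and $L^1\subset Z$, the bracket is a smooth map $Y\to Z$. Its derivative has norm $O(\|\theta\|_Y)$ on the unit ball. By Lemma 5 and the inverse function theorem, there is $\delta_0>0$ such that $\|q\|_Z<\delta_0$ implies
$$q=M(\theta),\qquad\|\theta\|_Y\simeq\|q\|_Z,$$
with $\theta$ depending smoothly on $q$. Moreover the operator
$$\mathcal L=dM(\theta)=\partial^2+2v\partial-4\Lambda e^{-4\theta}$$
has a uniformly bounded inverse $Z\to Y$.

If $q\in\mathcal S$, then $\theta\in\mathcal S$. Indeed, $y=e^\theta-1$ vanishes at infinity and solves
$$-y''+\Lambda(1+e^{-\theta}+e^{-2\theta}+e^{-3\theta})y=-qe^\theta.$$
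The maximum principle gives $|y|\le(1-\partial^2)^{-1}|qe^\theta|$, so $y$ decays rapidly. The equation gives the same for its derivatives.

We now work on a time interval around $0$ on which $\|q(t)\|_Z<\delta_0$. There $\theta\in C^1_tY$.

**Step 2: the equation for $\theta$.** Define $R\in Y$ by
$$\theta_t=-v''+2v^3+6(\Lambda n+V)v+R. \tag{10}$$
We claim that
$$\|R\|_Y\lesssim\|\theta\|_Y. \tag{11}$$

For constant $\Lambda$ there is an algebraic identity
$$\mathcal L(-v''+2v^3+6\Lambda nv)=-q'''+6qq'. \tag{12}$$
To check it, put $p=v'+v^2$, $N=\Lambda n$ and $P=\Lambda e^{-4\theta}$. Use Miura's identity $(\partial^2+2v\partial)(-v''+2v^3)=-p'''+6pp'$ and
$$N'=-4vP,\quad N''=(16v^2-4v')P,\quad N'''=(48vv'-4v''-64v^3)P.$$
Both sides of (12) then equal
$$-p'''+6pp'+6Nq'+(4v''-72vv'+40v^3)P.$$

For variable $\Lambda$ we have $q_t=\mathcal L\theta_t$ and $q'=\mathcal Lv+\Lambda'n$. By (12), only terms containing $V$ or a derivative of $\Lambda$ survive:
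$$\begin{aligned}\mathcal LR={}&-\Lambda'''n-3\Lambda''n'-3\Lambda'n''+6\Lambda'nq-6\Lambda''nv-12\Lambda'\big((nv)'+nv^2\big)\\&+6V'q+6V\Lambda'n-6V''v-12V'(v'+v^2).\end{aligned}$$
Insert $q=v'+v^2+\Lambda n$ and $n'=-4v(1+n)$. This gives
$$\mathcal LR=6\Lambda n\Big(\Lambda'n+V'+\frac{V\Lambda'}{\Lambda}\Big)+(c_1v)'+c_2v^2+c_3v+c_4n.$$
The $c_i$ are polynomials in $n,\Lambda',\Lambda'',\Lambda''',V',V''$, so they are bounded.

By (4), the functions $\Lambda'$, $V'$ and $V\Lambda'/\Lambda$ are bounded in $W^{1,\infty}$. Hence the first term is $\Lambda b$ with $\|b\|_Y\lesssim\|\theta\|_Y$. The other terms are $O(\|\theta\|_Y)$ in $H^{-1}+L^1\subset Z$. Applying $\mathcal L^{-1}$ proves (11).

**Step 3: two identities.** Let $f(\theta)$ be smooth with $f(0)=0$. Dots denote $\theta$-derivatives, and $f^\flat(\theta)=\int_0^\theta n\dot f$. For weights $\mu(x)$ and $\phi(x)$, equation (10) and integration by parts give
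$$\begin{aligned}\frac d{dt}\int\mu f=\int&\ \mu'''f-\tfrac32\mu'\ddot fv^2+\mu\big(2\dot f-\tfrac12\dddot f\big)v^3\\&-6(\mu\Lambda)'f^\flat-6(\mu V)'f+\mu\dot fR,\end{aligned} \tag{13}$$
$$\begin{aligned}\frac d{dt}\int\phi v^2=\int&-3\phi'(v'^2+v^4)+\phi'''v^2-6\phi'(\Lambda n+V)v^2\\&+6\phi(\Lambda'n+V')v^2-24\phi\Lambda e^{-4\theta}v^3+2\phi vR'.\end{aligned} \tag{14}$$
We apply (13) to
$$\sigma=\sinh^2\theta,\qquad h=e^{-4\theta}(1-e^{2\theta})^3=e^{-4\theta}-3e^{-2\theta}+3-e^{2\theta}.$$
These functions satisfy
$$2\dot\sigma-\tfrac12\dddot\sigma=0,\qquad 2\dot h-\tfrac12\dddot h=24e^{-4\theta}.$$
Also $h$ and $\sigma^\flat$ vanish to third order at $\theta=0$, and $h^\flat$ to fourth order. Therefore the $v^3$ terms cancel in $\frac d{dt}\int\phi(v^2+\Lambda h)$.

**Step 4: proof of (8).** Set
$$\mathcal H=\int v^2+\Lambda h+\omega\sigma.$$
By (5), $\mathcal H\simeq\|\theta\|_Y^2$ if $\delta_0$ is small. By (4),
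$$|(\Lambda^2)'|+|(\Lambda V)'|\lesssim\Lambda,\qquad|(\omega\Lambda)'|+|(\omega V)'|\lesssim\omega.$$
So (13) and (14), with $\phi=1$, give
$$\Big|\frac{d\mathcal H}{dt}\Big|\lesssim\int v^2+\omega\theta^2+\Lambda|\theta|^3+|vR'|+\omega|\theta R|+\Lambda\theta^2|R|\lesssim\mathcal H.$$
The last inequality uses (5) and (11). For small $\delta$, Gronwall's lemma and a continuity argument give $\|\theta(t)\|_Y\lesssim\varepsilon$ on all of $[-T,T]$. This proves (8).

**Step 5: proof of (9).** Take $g=\Lambda n$ and $\phi(x)=\int_{-\infty}^x\zeta^2$. Since $\Lambda|\theta|\lesssim|g|$, the same identities give
$$\frac d{dt}\int\phi(v^2+\Lambda h)+3\int\zeta^2(v'^2+v^4)\le C_\zeta\varepsilon^2+C\int\zeta^2\big(|g|v^2+\varepsilon^2g^2\big).$$
Furthermore,
$$\int\zeta^2|g|v^2\le\|\zeta g\|_2\|\zeta v\|_\infty\|v\|_2\le C_\zeta\,\varepsilon\|\zeta g\|_2\big(\varepsilon+\|\zeta v'\|_2\big).$$
Absorb $\|\zeta v'\|_2$ on the left and integrate in time. The boundary terms are $O(\varepsilon^2)$. Since $q-g=v'+v^2$, we obtain (9). ∎

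## 5. Rigidity

Let $f=p'+p^2+r$ with real $p\in L^2_{\rm loc}$ and $r\in L^1_{\rm loc}$. The equation $\psi''=(f-z)\psi$ is equivalent to the system
$$\psi'=p\psi+\eta,\qquad\eta'=(r-z)\psi-p\eta. \tag{15}$$
Write $f_j\Rightarrow f$ if there are such representations with $p_j\rightharpoonup p$ weakly in $L^2_{\rm loc}$ and $r_j\rightharpoonup r$ weakly in $L^1_{\rm loc}$.

In that case, solutions of (15) with convergent Cauchy data converge locally uniformly. This follows from Gronwall's lemma, equi-integrability and the Arzelà–Ascoli theorem. Strong convergence in $H^{-1}_{\rm loc}$ implies $f_j\Rightarrow f$: take convergent primitives $p_j$, and $r_j=-p_j^2$.

**Lemma 9.** *Let $u_0=a'+f$ with $a\in L^2$ and $|f|\lesssim\langle x\rangle$. Then $\psi''=(u_0-z)\psi$ does not have two independent solutions in $L^2(0,\infty)$. The same holds on $(-\infty,0)$.*

*Proof.* Let $\psi\in L^2(0,\infty)$ be a solution. Let $\chi$ be a cutoff equal to $1$ on $[L,2L]$ and supported in $[L/2,3L]$, and put $y=\chi\psi$. Testing the equation with $\chi^2\bar\psi$ gives
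$$\|y'\|_2^2\le CL+C\|a\|_2\|y\|_2^{1/2}\|y'\|_2^{3/2}.$$
Thus $\|y'\|_2^2\lesssim L$. Integrating the constant Wronskian $W$ of two such solutions over $[L,2L]$ gives $L|W|\lesssim L^{1/2}$. So $W=0$. ∎

Every element of $V(0)+X$ has this form, since $Y_0\subset L^\infty$.

**Proposition 10.** *Let $u_j$ be tame solutions on $[0,T]$, whose growth constants may depend on $j$. Suppose that $u_j(0)\Rightarrow u_0$, with $u_0$ as in Lemma 9. Suppose also that, for every $\chi\in C_c^\infty(\mathbb R)$,*
$$\sup_j\Big(\|\chi u_j\|_{L^\infty_tH^{-1}}+\|\chi u_j\|_{L^2_{t,x}}\Big)<\infty. \tag{16}$$
*Then the sequence $u_j(T)$ has at most one limit point in $H^{-1}_{\rm loc}$.*

*Proof.* We often drop the index $j$. All constants are independent of it. By (1), the Lax system
$$\psi''=(u-z)\psi,\qquad\psi_t=(2u+4z)\psi'-u'\psi \tag{17}$$
is compatible, so its solution space is two-dimensional. Suppose $\varphi$ solves it with parameter $z_0$. Then $B=\varphi\psi'-\varphi'\psi$ satisfies
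$$B'=(z_0-z)\varphi\psi,\qquad B_t=(z_0-z)\big[4\varphi'\psi'+(4z+4z_0-2u)\varphi\psi\big]. \tag{18}$$

Let $c_j,d_j$ solve (17) with $(\psi,\psi'-p_j\psi)$ equal to $(1,0)$ and $(0,1)$ at $x=t=0$. Here $p_j$ comes from the representation of $u_j(0)$, and it is continuous because $p_j'\in L^1_{\rm loc}$. These solutions are entire in $z$, are real for real $z$, and have Wronskian $1$.

**Step 1: Weyl solutions.** For $z\notin\mathbb R$ put $J=\operatorname{Im}(\bar\psi\psi')/\operatorname{Im}z$. Taking $\varphi=\bar\psi$ in (18) gives
$$J'=-|\psi|^2,\qquad J_t+(2u-8\operatorname{Re}z)J'=-4|\psi'|^2.$$
So $J$ is nonincreasing along the curves $dx/dt=2u-8\operatorname{Re}z$. These curves exist on all of $[0,T]$ because $u$ is tame.

There is a solution $\psi_+$ with $J(\cdot,T)>0$. To obtain it, normalize the solution vanishing at $(L,T)$ and let $L\to+\infty$ along a subsequence. The limit has $J(\cdot,T)\ge0$, and $J$ is strictly decreasing in $x$. Likewise there is $\psi_-$ with $J(\cdot,0)<0$. By monotonicity along the curves, these signs hold throughout $\mathbb R\times[0,T]$.

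In particular $\psi_\pm$ never vanish, and we normalize them as
$$\psi_{j,\pm}=c_j+\alpha_{j,\pm}d_j.$$
At $t=0$ we have
$$\int_0^\infty|\psi_{j,+}|^2\le J(0,0)=\frac{\operatorname{Im}\alpha_{j,+}}{\operatorname{Im}z},$$
and $c_j,d_j$ converge locally uniformly to a fundamental system for $u_0$. The left side is at least $C^{-1}|\alpha_{j,+}|^2-C$, so $\alpha_{j,+}$ is bounded. By Fatou's lemma, each of its limit points yields a solution in $L^2(0,\infty)$. Lemma 9 shows that $\alpha_{j,+}(z)$ converges. The same holds for $\alpha_{j,-}(z)$.

**Step 2: bounds along rays.** Fix a compact interval $I=[x_-,x_+]$ around $0$. Let $z=-\kappa^2$, where $\arg\kappa\in(0,\pi/2)$ is fixed and $|\kappa|$ is large. We show that, on $I\times[0,T]$,
$$|\psi_\pm|\simeq|e^{\mp(\kappa x-4\kappa^3t)}|,\qquad|\alpha_--\alpha_+|\simeq|\kappa|. \tag{19}$$

Let $\chi\in C_c^\infty$ equal $1$ on $[x_--2,x_++2]$, and put $G(t)=1+\|\chi u(t)\|_2$. The operators $(\partial\mp2\kappa)^{-1}$ map $H^{-1}$, $L^2$ and $L^1$ into $L^2$, with norms $O(1)$, $O(|\kappa|^{-1})$ and $O(|\kappa|^{-1/2})$ respectively. By (16) and contraction, at each time we can solve
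$$y_\pm'\mp2\kappa y_\pm+y_\pm^2=\chi u,\qquad\|y_\pm\|_2\lesssim\min(1,G/|\kappa|).$$
Where $\chi=1$, both $\mu_\pm=\mp\kappa+y_\pm$ and $m_\pm=\psi_\pm'/\psi_\pm$ solve the Riccati equation $m'+m^2=u-z$.

Choose $x_0\in[x_--2,x_--1]$ with $|y_+(x_0)|+|y_-(x_0)|\lesssim1$. Since $\operatorname{Im}z<0$, Step 1 gives $\operatorname{Im}m_->0$. On the other hand $-\operatorname{Im}\mu_+(x_0)\gtrsim|\kappa|$. Therefore
$$\rho=\frac{m_--\mu_-}{m_--\mu_+}=1-\frac{\mu_--\mu_+}{m_--\mu_+}$$
is $O(1)$ at $x_0$. Its denominator does not vanish on $[x_0,x_+]$, by uniqueness for the Riccati equation.

Since $\rho'=(\mu_+-\mu_-)\rho$, we get $|\rho|\lesssim e^{-2\operatorname{Re}\kappa}$ on $I$. Now
$$m_--\mu_-=\frac\rho{1-\rho}(\mu_--\mu_+).$$
Hence $w=m_--\kappa$ satisfies
$$\|w\|_{L^2(I)}\lesssim\min(1,G/|\kappa|).$$
The equation $w'=u-2\kappa w-w^2$ then gives $\|w'\|_{L^1(I)}+\|w\|_{L^\infty(I)}\lesssim G$.

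Let $\ell=\log\psi_--\kappa x+4\kappa^3t$, with $\ell(0,0)=0$. By (17),
$$\ell'=w,\qquad\ell_t=-w''+6\kappa w^2+2w^3.$$
For a fixed test function $\beta$ supported in $I$ with $\int\beta=1$, it follows that
$$\Big|\frac d{dt}\int\beta\ell\Big|\lesssim G,\qquad\Big\|\ell-\int\beta\ell\Big\|_{L^\infty(I)}\lesssim1.$$
By (16), $|\ell|\lesssim1$ on $I\times[0,T]$. The argument for $\psi_+$ is the same, starting to the right of $I$.

Finally, $\alpha_--\alpha_+$ equals the Wronskian $\psi_+\psi_-(m_--m_+)$. Evaluate it at $t=0$, at a point of $I$ where $m_--m_+=2\kappa+O(1)$. This proves (19).

**Step 3: finite order.** Fix one $z_0$ to which Step 2 applies. Put $\varphi=\psi_-(\cdot\,;z_0)$ and $m=\varphi'/\varphi$, so that $|\varphi|\simeq1$ on $I\times[0,T]$. For any $z\in\mathbb C$ and $\psi\in\{c_j,d_j\}$, put $F=\psi/\varphi$. By (17) and (18),
$$F'=\varphi^{-2}B,\qquad B'=(z_0-z)\varphi^2F,$$
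$$F_t=(2u+4z)\varphi^{-2}B+4(z-z_0)mF,$$
$$B_t=(z_0-z)\big[4mB+(4m^2+4z+4z_0-2u)\varphi^2F\big].$$
The values of $F$ and $B$ at $(0,0)$ are bounded, because $\alpha_{j,-}(z_0)$ is bounded. By (16) and Step 2, there is $x_j\in I$ with
$$\int_0^T(|u|+|m|^2)(x_j,t)\,dt\lesssim1.$$
Apply Gronwall's lemma along the path $(0,0)\to(x_j,0)\to(x_j,T)\to(x,T)$. It gives
$$|c_j(x,T;z)|+|d_j(x,T;z)|\le Ce^{C|z|^2},\qquad x\in I,\ z\in\mathbb C. \tag{20}$$

**Step 4: comparison.** Take two subsequences, the second marked by tildes, with $u_j(T)\to f$ and $\tilde u_j(T)\to\tilde f$ in $H^{-1}_{\rm loc}$. Fix $x$ and set
$$D_j(z)=(c_j\tilde d_j-d_j\tilde c_j)(x,T;z).$$
By (20), the $D_j$ form a normal family. Any limit $D$ is entire and satisfies $|D|\le Ce^{C|z|^2}$.

For fixed nonreal $z$, Step 1 gives $\alpha_{j,\pm}-\tilde\alpha_{j,\pm}\to0$. Therefore
$$(\alpha_{j,-}-\alpha_{j,+})D_j=\psi_{j,+}\tilde\psi_{j,-}-\psi_{j,-}\tilde\psi_{j,+}+o(1).$$
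By (19), $D(z)=O(|z|^{-1/2})$ along each ray in the open lower half-plane. By conjugation the same holds in the upper half-plane. Apply the Phragmén–Lindelöf principle in sectors of opening less than $\pi/2$ bounded by nonreal rays. It shows that $D$ is bounded, so $D=0$.

Now take $z=0$ and $t=T$. The functions $c_j,d_j$ are locally bounded by (20), and $u_j(T)\Rightarrow f$. Expanding them in a convergent fundamental system shows that a subsequence converges locally uniformly to real solutions $c,d\in H^1_{\rm loc}$ of $\psi''=f\psi$ with Wronskian $1$. We obtain $\tilde c,\tilde d$ for $\tilde f$ in the same way.

Since $c\tilde d=d\tilde c$ everywhere, $(\tilde c,\tilde d)=\lambda(c,d)$ with
$$\lambda=\frac{c\tilde c+d\tilde d}{c^2+d^2}\in H^1_{\rm loc}.$$
Comparing Wronskians gives $\lambda^2=1$, so $\lambda$ is constant. Thus $(f-\tilde f)c=(f-\tilde f)d=0$. As $c^2+d^2>0$, we conclude that $f=\tilde f$. ∎

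The symmetry $(x,t)\mapsto(-x,-t)$ gives the same result for negative times.

## 6. Proofs of the theorems

### Theorem 1 for $E=X$ and $E=H^{-1}$

Use the family of weights for which $Z_0=E$. Let $q_j$ be Schwartz solutions whose initial data converge in $E$. By Lemma 5(b),
$$\varepsilon_K:=\sup_j\|q_j(0)\|_{Z_K}\to0.$$
By (8) and Lemma 5(b) again, the set $\{q_j(t):j\ge1,\ |t|\le T\}$ is precompact in $E$.

Let $g_{j,K}$ be given by Proposition 8. For fixed large $K$, the functions $\zeta g_{j,K}$ are bounded in $L^\infty_tH^1$. So (9) shows that $\zeta q_j$ is bounded in $L^2_{t,x}$. Thus $u_j=V+q_j$ satisfies (16). By Proposition 10 and precompactness, $q_j(t)$ converges in $E$ for every $t$. By dominated convergence, $\zeta q_j$ converges in $L^2_tH^{-1}$.

Next, insert $\|\zeta g_{j,K}\|\le\|\zeta q_j\|+\|\zeta(q_j-g_{j,K})\|$ into (9). For large $K$ this gives
$$\|\zeta(q_j-g_{j,K})\|_{L^2_{t,x}}\le C\varepsilon_K.$$
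Hence the part of $\zeta q_j$ with spatial frequencies $|\xi|>N$ has $L^2_{t,x}$ norm at most $C\varepsilon_K+C_K/N$. It follows that $q_j$ converges in $L^2_tL^2_{x,\rm loc}$, and that the limit solves (3) in distributions.

For a test function $\chi$,
$$\frac d{dt}\int\chi q_j=\int\chi'''q_j-3\chi'q_j^2-6\chi'Vq_j.$$
The right side converges in $L^1(-T,T)$, so $\int\chi q_j(t)$ converges uniformly in $t$. Together with precompactness, this gives convergence in $C([-T,T];E)$.

The solution map therefore takes Cauchy sequences of Schwartz data to convergent sequences. So it has a unique continuous extension to $E$. The composition law passes to the limit, and it shows that $\Phi_{t_0,t_1}$ inverts $\Phi_{t_1,t_0}$. ∎

### Theorem 1 for $s>-1$

Put $\Gamma_\kappa=(\partial+2\kappa)^{-1}$ for real $\kappa\ge1$.

**Lemma 11.** *Let $k\ge0$ be an integer, and let $q$ be a Schwartz solution with $\sup_{|t|\le T}\|q(t)\|_{H^{k-1}}\le M$. There are $C$ and $\kappa_0$, depending only on $V,T,k,M$, such that*
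$$\|\Gamma_\kappa q(t)\|_{H^k}\le C\|\Gamma_\kappa q(0)\|_{H^k},\qquad|t|\le T,\ \kappa\ge\kappa_0.$$

*Proof.* The Leibniz rule and the $L^1\to L^2$ bound give
$$\|\Gamma_\kappa(fg)\|_{H^k}\lesssim\kappa^{-1/2}\|f\|_{H^k}\|g\|_{H^k}.$$
So for large $\kappa$ we can invert Gardner's map by contraction:
$$q=w'+S,\qquad S=2\kappa w+w^2,\qquad\|w\|_{H^k}\simeq\|\Gamma_\kappa q\|_{H^k}\lesssim1.$$
Here $w\in C^1_tH^k$, and integrating $w'+(2\kappa+w)w=q$ shows that $w(t)\in\mathcal S$. For $k\ge1$ the same equation gives $\|\kappa w\|_{H^{k-1}}\lesssim1$.

Gardner's identity $(\partial+2\kappa+2w)(-w'''+6Sw')=-q'''+6qq'$ yields
$$w_t=-w'''+6Sw'+6Vw'+R,\qquad R=\Gamma_\kappa(6V'S-2wR).$$
Since $2\kappa\Gamma_\kappa$ has norm at most $1$ on $H^k$, we obtain $\|R\|_{H^k}\lesssim\|w\|_{H^k}$.

For $k\ge3$, the commutator estimate gives
$$\Big|\frac d{dt}\|w\|^2_{H^k}\Big|\lesssim(1+\kappa\|w'\|_\infty)\|w\|_{H^k}^2\lesssim\|w\|_{H^k}^2.$$

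For $k\le2$, use
$$G_0=\int w^2,\qquad G_1=\int w'^2+4\kappa w^3+w^4,$$
$$G_2=\int w''^2+10Sw'^2+20\kappa^2w^4+12\kappa w^5+2w^6.$$
The vector field $-w'''+6Sw'$ conserves all three. This is immediate for $G_0$. For the others it follows from (7), since
$$G_1=\int q^2-4\kappa^2G_0,\qquad G_2=\int(q'^2+2q^3)-4\kappa^2G_1.$$

By the bound on $\kappa w$, each non-quadratic monomial in $G_k$ has $L^1$ norm $O(\|w\|_2\|w\|_{H^k})$. If one factor $w$ is replaced by $R$, the bound is $O(\|w\|_{H^k}\|R\|_{H^k})$. Hence $G_k+C_0G_0\simeq\|w\|_{H^k}^2$ for large $C_0$. By (6), its time derivative is $O(\|w\|_{H^k}^2)$. In all cases Gronwall's lemma finishes the proof. ∎

Now let Schwartz data $q_j(0)$ converge in $H^s$, and choose the integer $k$ with $k-1\le s<k$. The solutions are bounded in $H^{k-1}$, by Lemma 7 if $k\ge1$ and by the case $E=H^{-1}$ if $k=0$. For $\kappa\ge\kappa_0$,
$$\int\frac{\langle\xi\rangle^{2k}|\hat q_j(t,\xi)|^2}{(\xi^2+\kappa^2)^{k-s}}d\xi\lesssim\int\frac{\langle\xi\rangle^{2k}|\hat q_j(0,\xi)|^2}{(\xi^2+\kappa^2)^{k-s}}d\xi.$$
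For $s=k-1$ this is Lemma 11. Otherwise it follows by squaring that lemma and integrating, using
$$\int_\kappa^\infty\frac{\lambda^{2(s-k)+1}}{\xi^2+4\lambda^2}d\lambda\simeq(\xi^2+\kappa^2)^{s-k}.$$

The integral at time $0$ tends to $0$ as $\kappa\to\infty$, uniformly in $j$. The integral at time $t$ controls the $H^s$ norm of the frequencies $|\xi|>\kappa$. So convergence in $C_tH^{-1}$ improves to convergence in $C_tH^s$, and the extension follows as before.

If $q(0)\in\bigcap_kH^k$, then $q\in C_tH^k$ for all $k$, and (3) gives smoothness in time. ∎

### Theorem 2

Apply Proposition 10, on each interval $[0,t]$, to the sequence alternating between two tame solutions with the same initial value. For the second statement, interleave the tame solution with the approximations $V+q_j$ used above. ∎

### Theorem 3

As in Molinet [18], the mechanism is the failure of weak continuity of Miura's map. Fix a nonzero $\zeta\in C_c^\infty$ and put
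$$p_j=\sqrt2\,\zeta\sin jx,\qquad q_j(0)=p_j'.$$
Then $q_j(0)\to0$ in $H^s$ for $s<-1$.

Use the weights (H) with $K=0$, so that $\|q_j(0)\|_Z\le\sqrt2\|\zeta\|_2$. If $\zeta$ is small, Proposition 8 gives (16) for $u_j=V+q_j$. Since $p_j\rightharpoonup0$ and $p_j^2\rightharpoonup\zeta^2$,
$$u_j(0)=p_j'+p_j^2+\big(V(0)-p_j^2\big)\Rightarrow V(0)-\zeta^2.$$

By (16), there are $\gamma_m>0$ with
$$\sup_j\int_0^T\sum_m\gamma_m\|q_j(t)\|^2_{L^2(-m,m)}\,dt<\infty.$$
By Fatou's lemma, for almost every $t$ some subsequence of $q_j(t)$ is bounded in $L^2_{\rm loc}$. A further subsequence converges in $H^{-1}_{\rm loc}$.

Let $\tilde q$ be the Schwartz solution with $\tilde q(0)=-\zeta^2$. Interleave $u_j$ with $V+\tilde q$ and apply Proposition 10. The limit must be $\tilde q(t)$, which is nonzero by the uniqueness in Lemma 7. ∎

## 7. Proof of Corollary 4

Let $\mathcal O_\beta$ be the class of smooth functions with $\partial_x^kf=O(\langle x\rangle^{\beta-k})$ for all $k\ge0$, locally uniformly in $t$. We use three published facts.

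1. $U(x,0)=\sqrt[3]{-6x}+O(x^{-2})$ as $x\to\pm\infty$ [5].
2. For large $|x|$, $U(x,0)$ is holomorphic and $O(|x|^{1/3})$ in sectors around both real half-axes [7]. By Cauchy's estimates, $U(\cdot,0)\in\mathcal O_{1/3}$.
3. For $\beta<1$, KdV with data in $\mathcal O_\beta$ has a global solution in $\mathcal O_\beta$ ([2]; see [8, Theorem B.3]).

Let $\tilde U\in\mathcal O_{1/3}$ solve the first equation in (2) with $\tilde U(\cdot,0)=U(\cdot,0)$. We show that $\tilde U=U$.

Let $\Pi\in\mathcal O_1$ be the left side of the second equation in (2), evaluated on $\tilde U$. Then
$$\Pi_t+\tilde U\Pi_x+\tfrac1{12}\Pi_{xxx}=0,\qquad\Pi(\cdot,0)=0.$$
Indeed, this operator annihilates $x-t\tilde U$. The rest of $\Pi$ is a multiple of the variational derivative of the third integral in (7), evaluated at $-2\tilde U$. It therefore solves this adjoint linearized equation.

Integrating in time shows that $\Pi\in\mathcal O_\beta$ implies $\Pi\in\mathcal O_{\beta-2/3}$. So $\Pi$ is Schwartz in $x$. Then $\frac d{dt}\int\Pi^2=\int\tilde U_x\Pi^2$ forces $\Pi=0$.

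For any joint solution of (2) and any fixed $x$, the vector $(U,U_x,U_{xx},U_{xxx})$ obeys the same closed polynomial ODE in $t$. Hence $\tilde U=U$, and $-2U(x,12t)$ is a background.

Finally, $U_t=O(\langle x\rangle^{-1/3})$, so $t\mapsto U(\cdot,t)-\sqrt[3]{-6x}$ is continuous into $L^4\subset X$. Theorems 1 and 3 now give the corollary. ∎
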